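\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{example}[defn]{Example}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{bsc}{Band Sum Conjecture}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\qi}{{\mathbf i}}
\newcommand{\qj}{{\mathbf j}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Immersed disks, band sums and unknotting number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a band sum of two knots, neither of which has determinant one, cannot be unknotted by a single crossing change. The band is arbitrary. This proves the conjectured extension of Scharlemann's theorem to band sums for all such knots, and in particular for all alternating knots; the case of determinant one remains open. The same conclusion holds for any knot reached from the connected sum by a ribbon concordance. Consequently an immersed disk in the four-ball which is bounded by the connected sum and has one double point must have at least two local minima. The main step is an extension of Howie's solution of the Scott--Wiegold problem: the free product of three nontrivial cyclic groups and a free group of rank $n$ is not the normal closure of $n+1$ elements.
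\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A \emph{band sum} of knots $J_1$ and $J_2$ in $S^3$ is formed by placing the two knots on opposite sides of a two-sphere and joining them with a band. The band may be knotted, may link both knots, and may cross the sphere any number of times. If it crosses the sphere just once, the result is the connected sum $J_1\#J_2$. Scharlemann \cite{sch} proved that a connected sum of two nontrivial knots has unknotting number $u\ge2$. Zhang \cite{zhang} gave a second proof, by combining Montesinos' trick \cite{mont} with the theorem of Gordon and Luecke \cite{gl} that reducible surgeries on knots are integral. Both proofs make use of the decomposing sphere, which a general band sum does not have. The following statement appears as Conjecture 1.1 in recent work of Imori, Park and Taniguchi \cite{ipt}.

\begin{bsc}
If $J_1$ and $J_2$ are nontrivial knots, then no band sum of $J_1$ and $J_2$ has unknotting number one.
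\end{bsc}

In this article we prove the conjecture, for all bands, whenever neither knot has determinant one. We do not settle the remaining case, which is discussed in Subsection \ref{subsec:det1}.

Write $J\le K$ if there is a \emph{ribbon concordance} from $J$ to $K$. This means that for some $n\ge0$ the knot $K$ is obtained by $n$ band moves from the split union of $J$ and an $n$-component unlink. Miyazaki \cite{miyazaki} showed that every band sum $K$ of $J_1$ and $J_2$ satisfies $J_1\#J_2\le K$. Thus any lower bound for $u$ which is monotone under ribbon concordance gives information about the conjecture. Concordance invariants are bounds of this kind, as are the rank of the homology of a branched cover and the torsion order of knot Floer homology \cite{ae,jmz,zemke}. In \cite{ipt} the Chern--Simons filtration on singular instanton homology is used to obstruct unknotting sequences in which all crossing changes have the same sign, and this gives further evidence. Such bounds apply when the summands have suitable numerical invariants. We will see in Example \ref{eg:twist} that the first three of them already fail for the pair $4_1$ and $6_1$.

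Our approach follows that of Owens and Strle \cite{os}. They rearrange the crossing changes and band moves in an immersed disk so as to split off a concordance. They then find an obstruction to half-integer surgery which can be carried across the double branched cover of the concordance. Their obstruction is expressed in terms of correction terms, and survives every rational homology cobordism. An obstruction with that much invariance cannot prove the conjecture, since a composite knot may be concordant to a knot with unknotting number one. We keep their strategy but use a group-theoretic obstruction, which survives cobordisms without three-handles.

\begin{maintheorem}
\label{thm:band}
Let $J_1$ and $J_2$ be knots in $S^3$ with $\det J_1\ne1$ and $\det J_2\ne1$. If $K$ is a band sum of $J_1$ and $J_2$, or more generally if $J_1\#J_2\le K$, then $u(K)\ge2$.
\end{maintheorem}

This may be rephrased as a four-dimensional version of Scharlemann's theorem. A properly immersed disk in $B^4$ is \emph{normally immersed} if its only singularities are transverse double points in its interior. We always assume that the radius is a Morse function on the disk, and we refer to its local minima as minima of the disk.

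\begin{maincorollary}
\label{cor:disk}
Let $J_1$ and $J_2$ be knots with $\det J_1\ne1$ and $\det J_2\ne1$. Any normally immersed disk in $B^4$ with boundary $J_1\#J_2$ and at most one double point has at least two minima.
\end{maincorollary}

Disks with one double point and exactly two minima exist for infinitely many such connected sums; see Example \ref{eg:twist}.

Theorem \ref{thm:band} comes from a statement about three-manifolds. Let $Y_-$ and $Y_+$ be closed connected oriented three-manifolds. We say that a cobordism from $Y_-$ to $Y_+$ is a \emph{balanced ribbon cobordism} if it is obtained from $Y_-\times[0,1]$ by attaching $n$ one-handles and $n$ two-handles, for some $n\ge0$. By an Euler characteristic count, this includes all ribbon rational homology cobordisms in the sense of \cite{dlvw}.

\begin{maintheorem}
\label{thm:surgery}
Let $Y_1,Y_2,Y_3$ be closed connected oriented three-manifolds, each with nonzero first integral homology.
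\begin{enumerate}[(i)]
\item \label{item:two} If there is a balanced ribbon cobordism from $Y_1\#Y_2$ to $Y$, then $Y$ is not $p/q$ surgery on a knot in $S^3$ with $q\ge2$.
\item \label{item:three} If there is a balanced ribbon cobordism from $Y_1\#Y_2\#Y_3$ to $Y$, then $Y$ is not Dehn surgery on a knot in $S^3$.
\end{enumerate}
\end{maintheorem}

For the product cobordism, part \eqref{item:two} is contained in the work of Gordon and Luecke \cite{gl} and of Boyer \cite{boyer}, and part \eqref{item:three} is due to Howie \cite{howie}. Howie deduced it from his proof of the Scott--Wiegold conjecture, which asserts that a free product of three nontrivial cyclic groups is not the normal closure of one element. Each one-handle of a cobordism contributes an extra generator and each two-handle an extra relator, so we need the following stable form of his theorem. Here $F_n$ is the free group of rank $n$.

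\begin{maintheorem}
\label{thm:group}
Let $G_1,G_2,G_3$ be groups, each of which maps onto a nontrivial cyclic group. Then for every $n\ge0$, the free product
$$G_1*G_2*G_3*F_n$$
is not the normal closure of $n+1$ elements.
\end{maintheorem}

The proof brings together two known ideas. The first is Howie's use of a circle action on a space of $SU(2)$ representations, with the abelian representations as fixed points. The second is the degree argument of Gerstenhaber and Rothaus \cite{gr} for solving $n$ equations in $n$ unknowns in a compact Lie group, which was applied to ribbon concordance by Gordon \cite{gordon} and to ribbon cobordism in \cite{dlvw}. The two cannot simply be used one after the other, because the solutions of the $n$ equations need not be unique or depend continuously on the coefficients. We treat all $n+1$ equations at once, using the localisation formula in equivariant cohomology.

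The trivial band has also been studied by group-theoretic methods. The fact that a free product of two nontrivial cyclic groups is not normally generated by a proper power is due to Boyer \cite{boyer} and to Baumslag, Morgan and Shalen \cite{bms}. Joseph, Klug, Ruppik and Schwartz \cite{jkrs} used a result of this type to show that a connected sum of two 2-knots with nontrivial determinants has Casson--Whitney number at least two.

Theorem \ref{thm:surgery} applies to moves other than crossing changes. A \emph{rational replacement} exchanges one rational tangle in a knot for another. Its \emph{distance} is the intersection number of the meridians of the two solid tori covering the tangles. A band move has distance one and a crossing change has distance two.

\begin{maincorollary}
\label{cor:rational}
Let $J_1,J_2,J_3$ be knots, none of which has determinant one. If $J_1\#J_2\le K$, then $K$ cannot be unknotted by one rational replacement of distance at least two. If $J_1\#J_2\#J_3\le K$, then $K$ cannot be unknotted by one rational replacement of any distance, and in particular not by one band move.
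\end{maincorollary}

In the last section we give examples, and we verify the conjecture for all pairs of prime knots with at most ten crossings, except for those involving $10_{153}$.


\section{Geometric constructions}
\label{sec:geometric}

In this section we reduce Theorems \ref{thm:band} and \ref{thm:surgery} and Corollaries \ref{cor:disk} and \ref{cor:rational} to Theorem \ref{thm:group}. We write $\Sigma(L)$ for the double cover of $S^3$ branched along a link $L$. For a knot $J$, the group $H_1(\Sigma(J);\zz)$ has order $\det J$.

A ball which meets a link in a rational tangle is covered by a solid torus. Hence a rational replacement of distance $q$ changes the double branched cover by a Dehn surgery whose slope meets the meridian $q$ times. This is Montesinos' trick \cite{mont}, and we need two cases of it. Firstly, if a rational replacement of distance $q\ge1$ turns $K$ into the unknot, then
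\begin{equation}
\label{eq:mont}
\Sigma(K)\cong S^3_{p/q}(C)
\end{equation}
for some knot $C$ and some integer $p$ prime to $q$. Secondly, a band move changes the double branched cover by an integral surgery, that is, by attaching a two-handle.

\begin{lemma}
\label{lem:cob}
Let $L$ be the split union of knots $J_0,\dots,J_n$, some of which may be trivial, and let $K$ be a knot obtained from $L$ by $n$ band moves. Then there is a balanced ribbon cobordism from $\Sigma(J_0)\#\cdots\#\Sigma(J_n)$ to $\Sigma(K)$.
\end{lemma}

\begin{proof}
We have
$$\Sigma(L)\cong\Sigma(J_0)\#\cdots\#\Sigma(J_n)\,\#\,n(S^1\times S^2).$$
Thus attaching $n$ one-handles gives a cobordism from $\Sigma(J_0)\#\cdots\#\Sigma(J_n)$ to $\Sigma(L)$. The band moves give a cobordism from $\Sigma(L)$ to $\Sigma(K)$ consisting of $n$ two-handles.
\end{proof}

The next proposition is obtained by counting critical points in the factorisation of immersed disks given by Owens and Strle \cite[Proposition 2.1]{os}.

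\begin{proposition}
\label{prop:movie}
A knot $J$ bounds a normally immersed disk in $B^4$ with at most $r$ double points and exactly one minimum if and only if there is a knot $K$ with $J\le K$ and $u(K)\le r$.
\end{proposition}

\begin{proof}
Given $K$, we build the disk from the ribbon concordance, the trace of the crossing changes, and a standard disk for the unknot.

For the converse, read the disk as a movie which starts at $J$ and runs towards the centre of the ball. Local maxima of the radius appear as births of unknotted components, and the single minimum is the only death. Let $n$ be the number of births. Since a disk has Euler characteristic one, there are also $n$ band moves.

We may let all births happen first and the death last. Each of the remaining events is a band move or a crossing change, and takes place near an arc with its endpoints on the link. As in the proof of \cite[Proposition 2.1]{os}, general position allows us to draw all of these arcs disjointly on the split union of $J$ and the $n$ new components, and then to perform the moves in any order. Perform the band moves first, and call the resulting link $K$. The crossing changes take $K$ to the link which is present just before the death, and this is the unknot. It follows that $K$ is a knot with $u(K)\le r$, and by construction $J\le K$.
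\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}, assuming Theorem \ref{thm:group}]
Let $W$ be a balanced ribbon cobordism from $Y_-$ to $Y$, with $n$ handles of each index. Then
\begin{equation}
\label{eq:pi1}
\pi_1(W)\cong\big(\pi_1(Y_-)*F_n\big)\big/\nc{r_1,\dots,r_n},
\end{equation}
where $r_1,\dots,r_n$ are the attaching circles of the two-handles. Starting from $Y$, the cobordism is built with two-handles and three-handles only, so the map $\pi_1(Y)\to\pi_1(W)$ is onto.

Suppose that $Y=S^3_{p/q}(C)$ with $q\ge1$, and let $c\in\pi_1(Y)$ be the class of the core of the surgery solid torus. The meridian of $C$ winds $q$ times around this solid torus, so it represents a conjugate of $c^{\pm q}$. The meridian normally generates the group of $C$, and hence also its quotient $\pi_1(Y)$. Therefore the image of $c^q$ normally generates $\pi_1(W)$. Choose $\tilde c\in\pi_1(Y_-)*F_n$ with the same image in $\pi_1(W)$ as $c$. By \eqref{eq:pi1},
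\begin{equation}
\label{eq:trivial}
\big(\pi_1(Y_-)*F_n\big)\big/\nc{r_1,\dots,r_n,\tilde c^{\,q}}=1.
\end{equation}

Each $\pi_1(Y_i)$ maps onto a nontrivial cyclic group, since $H_1(Y_i;\zz)$ is nonzero and finitely generated. If $Y_-=Y_1\#Y_2\#Y_3$, then \eqref{eq:trivial} contradicts Theorem \ref{thm:group}. This proves \eqref{item:three}.

Now let $Y_-=Y_1\#Y_2$ and $q\ge2$, and let $z$ be a generator of $\zz/q$. Consider the group
$$\big(\pi_1(Y_1)*\pi_1(Y_2)*\zz/q*F_n\big)\big/\nc{r_1,\dots,r_n,\tilde c\,z^{-1}}.$$
Using the last relator to eliminate $z$ turns this into the group in \eqref{eq:trivial}. So it is trivial, which again contradicts Theorem \ref{thm:group}. This proves \eqref{item:two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:band} and Corollary \ref{cor:rational}]
If $K$ is a band sum of $J_1$ and $J_2$, apply Lemma \ref{lem:cob} to the split union of $J_1$ and $J_2$. If $J_1\#J_2\le K$, apply it to the split union of $J_1\#J_2$ and an unlink. In both cases we obtain a balanced ribbon cobordism from $\Sigma(J_1)\#\Sigma(J_2)$ to $\Sigma(K)$. The two summands have nonzero first homology, by the hypothesis on determinants.

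By Theorem \ref{thm:surgery}\eqref{item:two}, the manifold $\Sigma(K)$ is not a non-integral surgery on a knot in $S^3$. In particular it is not $S^3$, which is $1/2$ surgery on the unknot, and so $K$ is nontrivial. By \eqref{eq:mont}, no rational replacement of distance at least two unknots $K$. This proves the first part of Corollary \ref{cor:rational}, and the case of a crossing change gives Theorem \ref{thm:band}. The second part of the corollary follows in the same way from Theorem \ref{thm:surgery}\eqref{item:three}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disk}]
Every disk has at least one minimum. If there were only one, then Proposition \ref{prop:movie} would give a knot $K$ with $J_1\#J_2\le K$ and $u(K)\le1$, contrary to Theorem \ref{thm:band}.
\end{proof}


\section{Representation-theoretic obstructions}
\label{sec:obstructions}

In this section we prove Theorem \ref{thm:group}.

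We regard $SU(2)$ as the group of unit quaternions $a+b\qj$ with $a,b\in\cc$, and $U(1)$ as the subgroup where $b=0$. Let $S^2$ be the sphere of imaginary unit quaternions. For $0<\theta<\pi$, the conjugacy class of $e^{\qi\theta}$ consists of the elements $\cos\theta+v\sin\theta$ with $v\in S^2$. The circle $T=U(1)/\{\pm1\}$ acts by conjugation, with $e^{\qi\psi/2}$ sending $a+b\qj$ to $a+e^{\qi\psi}b\qj$.

We use equivariant cohomology with rational coefficients. Thus $H^*_T(\mathrm{pt})=\qq[y]$, where $y$ has degree two and is the Euler class of the representation of weight one. Let $M$ be a closed oriented manifold with a smooth action of $T$. Integration over $M$ is a map $H_T^*(M)\to\qq[y]$ which lowers degree by $\dim M$. The localisation formula of Berline and Vergne \cite{bv} and of Atiyah and Bott \cite{ab} states that for each $\alpha\in H_T^*(M)$,
\begin{equation}
\label{eq:loc}
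\int_M\alpha=\sum_N\int_N\frac{\alpha|_N}{e_T(\nu_N)}\qquad\text{in }\qq[y,y^{-1}].
\end{equation}
The sum is over the components $N$ of the fixed set, and $e_T(\nu_N)$ is the equivariant Euler class of the normal bundle of $N$.

\begin{proposition}
\label{prop:solve}
Let $F$ be the free group on $x_1,x_2,x_3,t_1,\dots,t_n$, and let $w_0,\dots,w_n$ be elements of $F$ with
\begin{equation}
\label{eq:words}
w_0\in x_1x_2x_3\,[F,F],\qquad w_j\in t_j\,[F,F]\quad\text{for }1\le j\le n.
\end{equation}
Let $\theta_1,\theta_2,\theta_3\in[\pi/3,\pi/2]$, not all equal to $\pi/3$. Then there is a homomorphism $\rho\colon F\to SU(2)$ such that
\begin{enumerate}[(i)]
\item $\rho(x_k)$ is conjugate to $e^{\qi\theta_k}$ for $k=1,2,3$;
\item $\rho(w_j)=1$ for $1\le j\le n$;
\item $\rho(w_0)=\pm1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M=S^2\times S^2\times SU(2)^n$, which has dimension $3n+4$. A point $(v_1,v_2,g_1,\dots,g_n)$ of $M$ determines a homomorphism $\rho\colon F\to SU(2)$ by
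$$\rho(x_k)=\cos\theta_k+v_k\sin\theta_k\quad(k=1,2),\qquad\rho(x_3)=e^{\qi\theta_3},\qquad\rho(t_j)=g_j.$$
Evaluation on the given words defines smooth maps
$$f_0\colon M\to SU(2),\qquad f\colon M\to SU(2)^n,$$
where $f_0(\rho)=\rho(w_0)$ and $f(\rho)=(\rho(w_1),\dots,\rho(w_n))$. Let $T$ act by conjugation on every factor. Since $T$ fixes $\rho(x_3)$, both maps are equivariant. Write $\one=(1,\dots,1)\in SU(2)^n$, and set
$$Z=f^{-1}(\one),\qquad U=M\setminus f_0^{-1}(\{\pm1\}).$$
These sets are invariant, with $Z$ closed and $U$ open. Suppose that the proposition is false. Then $Z\subset U$, and we will use this to construct a class for which \eqref{eq:loc} fails.

\smallskip
\emph{The class.} On $U$ we have an equivariant map
$$h\colon U\to S^2,\qquad h=\frac{\im f_0}{|\im f_0|},$$
where $\im$ denotes the imaginary part of a quaternion. Orient $S^2$ so that $T$ acts on the tangent space at $\qi$ with weight $1$. The weight at $-\qi$ is then $-1$. Let $\eta\in H^2_T(S^2)$ be the equivariant Poincar\'e dual of the point $\qi$, so that
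\begin{equation}
\label{eq:eta}
\eta|_{\qi}=y,\qquad\eta|_{-\qi}=0.
\end{equation}

The normal bundle of $U(1)^n$ in $SU(2)^n$ is the product bundle with fibre $(\cc\qj)^n$, on which $T$ acts with weight one. Its equivariant Euler class is therefore $y^n$. Fix an orientation of $U(1)^n$, and give $SU(2)^n$ the orientation determined by this one and by the complex orientation of the normal bundle. Let
$$\tau\in H_T^{3n}\big(SU(2)^n,\,SU(2)^n\setminus\{\one\}\big)$$
be the equivariant Thom class of the fixed point $\one$. The tangent space at $\one$ is the sum of the tangent space to $U(1)^n$, with trivial action, and the normal space. Hence the image of $\tau$ in $H_T^*(U(1)^n)$ is
\begin{equation}
\label{eq:tau}
\tau|_{U(1)^n}=y^n\xi,
\end{equation}
where $\xi\in H^n(U(1)^n)$ is the class with integral one.

Since $Z$ is closed and is contained in the open set $U$, excision gives
$$f^*\tau\cup h^*\eta\in H_T^{3n+2}(U,U\setminus Z)\cong H_T^{3n+2}(M,M\setminus Z).$$
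Let $\alpha$ be the image of this class in $H_T^{3n+2}(M)$. Its degree is smaller than the dimension of $M$, so
\begin{equation}
\label{eq:zero}
\int_M\alpha=0.
\end{equation}

\smallskip
\emph{The fixed set.} The fixed set of $T$ in $M$ consists of the four tori
$$N_\eps=\{\eps_1\qi\}\times\{\eps_2\qi\}\times U(1)^n,\qquad\eps=(\eps_1,\eps_2)\in\{\pm1\}^2.$$
We orient each of them as $U(1)^n$, and give $M$ the product orientation. By the description of the weights above,
\begin{equation}
\label{eq:euler}
e_T(\nu_{N_\eps})=\eps_1\eps_2\,y^{n+2}.
\end{equation}

A homomorphism $\rho\in N_\eps$ takes values in the abelian group $U(1)$. By \eqref{eq:words}, it follows that $f$ restricts to the obvious identification of $N_\eps$ with $U(1)^n$. It also follows that $f_0$ is constant on $N_\eps$, with value $e^{\qi\phi_\eps}$, where
$$\phi_\eps=\eps_1\theta_1+\eps_2\theta_2+\theta_3.$$
The hypothesis on the angles gives
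\begin{align*}
\pi<\phi_\eps&\le3\pi/2&&\text{if }\eps_1=\eps_2=1,\\
-2\pi/3\le\phi_\eps&\le-\pi/6&&\text{if }\eps_1=\eps_2=-1,\\
\pi/6\le\phi_\eps&\le2\pi/3&&\text{if }\eps_1\ne\eps_2.
\end{align*}
In each case $\sin\phi_\eps$ is nonzero and has sign $-\eps_1\eps_2$. Thus $N_\eps$ is contained in $U$, and $h$ maps it to the point $-\eps_1\eps_2\qi$. Using \eqref{eq:eta} and \eqref{eq:tau} we find
\begin{equation}
\label{eq:restrict}
\alpha|_{N_\eps}=\begin{cases}y^{n+1}\xi&\text{if }\eps_1\eps_2=-1,\\0&\text{if }\eps_1\eps_2=1.\end{cases}
\end{equation}

\smallskip
\emph{The contradiction.} Two of the four tori have $\eps_1\eps_2=-1$. Substituting \eqref{eq:euler} and \eqref{eq:restrict} in \eqref{eq:loc} gives
$$\int_M\alpha=2\cdot\frac{y^{n+1}}{-y^{n+2}}=-\frac2y,$$
which contradicts \eqref{eq:zero}.
\end{proof}

For $n=0$ the proof is a cohomological version of Howie's argument \cite{howie}. The class $f^*\tau$ is the equivariant counterpart of the degree used by Gerstenhaber and Rothaus. It allows us to restrict attention to the solution set $Z$ without knowing anything about its structure.

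\begin{proof}[Proof of Theorem \ref{thm:group}]
Each $G_k$ maps onto a cyclic group of prime order $p_k$. The property of being the normal closure of $n+1$ elements passes to quotients, so it is enough to consider
$$G=\langle x_1,x_2,x_3,t_1,\dots,t_n\mid x_1^{p_1},x_2^{p_2},x_3^{p_3}\rangle.$$
Suppose that $G$ is the normal closure of $w_0,\dots,w_n$. Then the classes $[w_0],\dots,[w_n]$ generate
$$H_1(G)=A\oplus\zz^n,\qquad A=\zz/p_1\oplus\zz/p_2\oplus\zz/p_3.$$

We first arrange that \eqref{eq:words} holds. The images of the $w_j$ in $\zz^n$ define a surjection $\zz^{n+1}\to\zz^n$, which splits. Any change of basis of $\zz^{n+1}$ is induced by Nielsen moves on $(w_0,\dots,w_n)$, and these moves preserve the normal closure. We may therefore assume that the images in $\zz^n$ of $w_0,w_1,\dots,w_n$ are $0,[t_1],\dots,[t_n]$ respectively.

An integer combination of the $[w_j]$ now lies in $A$ only if it is a multiple of $[w_0]$. Hence $[w_0]$ generates $A$, and in particular the three primes are distinct. Replacing each $x_k$ by another generator of the same cyclic factor, we may assume that $[w_0]=[x_1]+[x_2]+[x_3]$. Next replace each $t_j$ by its product with a suitable word in $x_1,x_2,x_3$, so that $[w_j]=[t_j]$ for $j\ge1$. The new generators give the same presentation of $G$.

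Finally choose words in the free group $F$ which represent $w_0,\dots,w_n$. Multiplying a word by $x_k^{\pm p_k}$ does not change the element of $G$ which it represents. So we may choose the words to satisfy \eqref{eq:words}.

Now set
$$\theta_k=\frac{\lfloor p_k/2\rfloor}{p_k}\,\pi\qquad(k=1,2,3).$$
These angles lie in $[\pi/3,\pi/2]$, and $\theta_k=\pi/3$ only if $p_k=3$. Since the primes are distinct, Proposition \ref{prop:solve} applies. It gives a homomorphism $\rho\colon F\to SU(2)$ which sends each $w_j$ to $\pm1$. Since $p_k\theta_k$ is a multiple of $\pi$, it also sends each $x_k^{p_k}$ to $\pm1$. Composing with the projection to $SO(3)=SU(2)/\{\pm1\}$ we obtain a homomorphism
$$G/\nc{w_0,\dots,w_n}\longrightarrow SO(3).$$
The image of $x_1$ is a rotation through the angle $2\theta_1\in[2\pi/3,\pi]$, so it is nontrivial. This contradicts the assumption that $w_0,\dots,w_n$ normally generate $G$.
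\end{proof}

The bound in Theorem \ref{thm:group} is sharp. If $p_1\ne p_2$, then the group $G$ above is the normal closure of the $n+2$ elements $x_1x_2$, $x_3$ and $t_1,\dots,t_n$.


\section{Examples}
\label{sec:examples}

Let $\Ord(K)$ be the order of the torsion submodule of the knot Floer homology $HFK^-(K)$, that is, the least power of the polynomial variable which annihilates it. We use the following known facts.
\begin{enumerate}[(a)]
\item \label{fa} $u(K)\ge\Ord(K)$ \cite{ae}.
\item \label{fb} If $J\le K$, then $HFK^-(J)$ injects into $HFK^-(K)$ \cite{zemke}, and so $\Ord(J)\le\Ord(K)$.
\item \label{fc} $\Ord(J_1\#J_2)=\max\{\Ord(J_1),\Ord(J_2)\}$ \cite{jmz}.
\item \label{fd} $\Ord(T_{p,q})=\min\{p,q\}-1$ for the torus knot $T_{p,q}$ \cite{jmz}.
\end{enumerate}

\subsection{Sums of twist knots}
The following family shows that Theorem \ref{thm:band} goes beyond the standard lower bounds, and that Corollary \ref{cor:disk} is sharp.

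\begin{example}
\label{eg:twist}
For $k\ge1$ let $W_k$ be the twist knot with Conway polynomial $1-kz^2$, so that $W_1=4_1$ and $W_2=6_1$. Let $J$ be the connected sum of $W_{k+1}$ and the mirror image $-W_k$. Then:
\begin{enumerate}[(i)]
\item every band sum of $W_{k+1}$ and $-W_k$ has unknotting number at least two;
\item $J$ bounds a normally immersed disk with one double point and two minima, but none with one double point and one minimum;
\item $J$ has cyclic Alexander module, and $\Ord(J)=1$;
\item if $k=1$, then $J$ and all of these band sums are concordant to a knot with unknotting number one.
\end{enumerate}
\end{example}

\begin{proof}
The determinant of $W_k$ is $4k+1$, so Theorem \ref{thm:band} gives the first statement.

A crossing change in the twist region turns $W_{k+1}$ into $W_k$, and hence turns $J$ into $W_k\#-W_k$. Since $W_k$ has two bridges, the standard ribbon disk for this knot has two minima. Together with Corollary \ref{cor:disk} this gives the second statement.

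The Alexander module of a two-bridge knot is cyclic. The symmetrised Alexander polynomials satisfy
$$(k+1)\Delta_{W_k}-k\Delta_{W_{k+1}}=1,$$
so the module of $J$ is cyclic by the Chinese remainder theorem. The knot $J$ is nontrivial and alternating, so its knot Floer homology is thin and $\Ord(J)=1$.

Finally $6_1$ is slice and $u(4_1)=1$, and each band sum is concordant to $J$ by \cite{miyazaki}.
\end{proof}

The last statement shows that no concordance invariant can obstruct a band sum of $4_1$ and $6_1$ from having unknotting number one. It also shows that ribbon concordance cannot be weakened to concordance in Theorem \ref{thm:band}.

\subsection{Knots with low crossing number}

\begin{proposition}
\label{prop:small}
Let $J_1$ and $J_2$ be nontrivial knots, each of which is a quasi-alternating knot, a torus knot, or a prime knot with at most ten crossings other than $10_{153}$. Then every band sum of $J_1$ and $J_2$ has unknotting number at least two.
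\end{proposition}

\begin{proof}
If neither knot has determinant one, this is Theorem \ref{thm:band}. The only quasi-alternating knot with determinant one is the unknot. The only prime knots with at most ten crossings and determinant one are $10_{124}=T_{3,5}$ and $10_{153}$ \cite{knotinfo}. So in the remaining case one summand is a torus knot $T_{p,q}$ with determinant one, up to mirror image. Since $\det T_{2,q}=q$, we have $p,q\ge3$. This case follows from earlier work: if $K$ is the band sum, then $J_1\#J_2\le K$ by \cite{miyazaki}, and \eqref{fa}--\eqref{fd} give
$$u(K)\ge\Ord(K)\ge\Ord(T_{p,q})\ge2.\qedhere$$
\end{proof}

\subsection{Knots with determinant one}
\label{subsec:det1}
By Theorem \ref{thm:band}, a counterexample to the Band Sum Conjecture must have a summand with determinant one. By \eqref{fa}--\eqref{fc}, both summands must also have torsion order one. We have not been able to exclude such examples.

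If $\det J=1$, then $\pi_1(\Sigma(J))$ is perfect. The circle action and the four fixed tori in the proof of Proposition \ref{prop:solve} come from nontrivial abelian representations of the free factors, and a perfect group has none. The arguments of Section \ref{sec:geometric} do not otherwise use the determinant. They would prove the full conjecture if the conclusion of Theorem \ref{thm:group} were known for $n=1$ and $G_3=\zz/2$, with $G_1$ and $G_2$ the fundamental groups of the double branched covers of arbitrary nontrivial knots.

\end{document}
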